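\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
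\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Noncommutative Hodge--de Rham degeneration with compact supports}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16E40, 19D55, 14A22}
\keywords{cyclic homology, Hodge--de Rham degeneration, DG-categories, cyclotomic Frobenius}

\begin{abstract}
Kontsevich proposed two extensions of the noncommutative Hodge--de Rham degeneration in characteristic zero, one for proper DG-algebras and one for smooth DG-algebras. Efimov disproved both in general. By Kaledin's theorem, the first holds for proper subcategories of smooth and proper DG-categories.

In this article, we show that the ambient category need not be proper. The conjecture for proper DG-algebras holds for the finite-dimensional modules over any DG-algebra which has a finite type model, over a finitely generated ring, with homology bounded above. In particular, it holds for every proper subcategory of a smooth DG-category which is proper over an affine scheme of finite type. For such smooth categories, we also prove the part of the second conjecture which concerns the first differential. The proof uses the cyclotomic Frobenius to write Chern characters as finite sums of external products, in a $p$-adic form of cyclic homology where the classes hit by differentials are $p$-power torsion.
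\end{abstract}

\maketitle

\section{Introduction}

This article proves a Hodge--de Rham degeneration theorem for the ``compactly supported'' objects of a smooth DG-category which is not necessarily proper. It establishes Kontsevich's degeneration conjecture for the proper DG-algebras which arise in this way, under a boundedness condition on the ambient category. We begin with the history of the conjecture. Throughout, $k$ is a field of characteristic $0$.

Deligne and Illusie \cite{DI} proved the degeneration of the Hodge--de Rham spectral sequence of a smooth proper variety by reduction modulo large primes. For a DG-algebra $P$, the counterpart of degeneration is the vanishing of Connes' map $B\colon \HC_n(P)\to\HH_{n+1}(P)$, or equivalently of the boundary map $\delta\colon\HH_n(P)\to\HC^-_{n+1}(P)$, for all $n$. When $P$ is smooth and proper over $k$, this was conjectured by Kontsevich and Soibelman \cite{KS} and proved by Kaledin \cite{Kal}. Mathew \cite{Mat} gave another proof by topological Hochschild homology. Brav, Gao and Wang \cite{BGW} recently used these results and the cyclotomic Frobenius to prove vanishing theorems for traces, again in the smooth and proper case.

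Without smoothness or without properness, the maps $B$ and $\delta$ are usually nonzero. However, a proper DG-algebra $P$ still has a Mukai pairing
\[ \langle-,-\rangle\colon \HH_*(P)\otimes\HH_*(P^{\op})\longrightarrow k, \]
induced by the functor $\Hom$, and the diagonal bimodule of a smooth DG-algebra $A$ still has a Chern character $\ch(A)\in\HH_*(A^{\op})\otimes\HH_*(A)$. Kontsevich conjectured the following two statements, see \cite{Efi}.
\begin{itemize}
\item[(P)] If $P$ is proper, then $\langle y,B\eta\rangle=0$ for all $y\in\HH_*(P)$ and $\eta\in\HC_*(P^{\op})$.
\item[(S)] If $A$ is smooth, then $(\id\otimes\delta)\ch(A)=0$.
\end{itemize}
Kaledin's theorem implies (P) when $\Perf(P)$ embeds fully faithfully into a smooth and proper DG-category, and (S) when $\Perf(A)$ has a smooth categorical compactification. Efimov \cite{Efi} found counterexamples to both statements, and deduced that such embeddings and compactifications do not always exist.

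It remains to understand where the conjectures do hold. In algebraic geometry, complexes with proper support on a smooth open variety satisfy (P), since the variety can be compactified. In the noncommutative setting, this argument is not available. We replace the compactification by the following condition, in which the grading is homological.

\begin{definition}\label{def:bounded}
Let $A$ be a DG-algebra over $k$. A \emph{bounded model} of $A$ is a DG-algebra $A_R$ of finite type over a finitely generated subring $R\subseteq k$, such that $A_R\otimes_Rk\simeq A$ and $\pi_nA_R=0$ for $n\gg0$. We say that $A$ is \emph{arithmetically bounded} if it has a bounded model.
\end{definition}

Here ``of finite type'' means homotopically finitely presented, which implies smooth. No finiteness is imposed on the homology of $A$, or on its Hochschild homology. A condition on integral models plays a similar role in the degeneration theorem of Kubrak and Prikhodko for stacks \cite{KP}. Our main result is the following.

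\begin{theorem}[\S\ref{sec:zero}]\label{thm:main}
Let $A$ be an arithmetically bounded DG-algebra over $k$, and $V$ an $A$-module with finite-dimensional total homology. Then the proper DG-algebra $P=\End_A(V)$ satisfies \textup{(P)}.
\end{theorem}

When $A$ is smooth and proper and $V=A$, the Mukai pairing is perfect, and we recover Kaledin's theorem. In many other cases as well, the hypothesis can be checked over $k$.

\begin{proposition}[\S\ref{sec:models}]\label{prop:examples}
The following DG-algebras over $k$ are arithmetically bounded:
\begin{enumerate}
\item finite cell DG-algebras whose generators have degrees $\le0$;
\item polynomial algebras in finitely many variables, enveloping algebras of finite-dimensional Lie algebras, and group algebras of groups with a finite classifying space;
\item smooth DG-algebras $A$ which receive a map $Z\to A$ from an arithmetically bounded DG-algebra, such that $A$ is a perfect left $Z$-module.
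\end{enumerate}
\end{proposition}

We say that a DG-algebra $A$ is \emph{proper over an affine base} if it is a DG-algebra over a finitely generated commutative $k$-algebra $Z$, and $\pi_*A$ is a finitely generated $Z$-module. This is the noncommutative analogue of a variety which is proper over an affine one. For such algebras, we get a statement without any arithmetic hypothesis.

\begin{corollary}[\S\ref{sec:models}]\label{cor:affine}
Let $A$ be a smooth DG-algebra over $k$ which is proper over an affine base. Then every proper DG-algebra $P$ with a fully faithful $k$-linear exact functor $\Perf(P)\to\Perf(A)$ satisfies \textup{(P)}.
\end{corollary}

Thus Efimov's proper counterexample has no categorical resolution even in this weaker sense. For (S), we obtain a partial result. Recall that the reduction of $\delta$ modulo the periodicity class is Connes' operator $B\colon\HH_n\to\HH_{n+1}$, the first differential of the Hodge--de Rham spectral sequence.

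\begin{theorem}[\S\ref{sec:models}]\label{thm:smooth}
Let $A$ and $A'$ be smooth DG-algebras over $k$, each proper over an affine base, and $E$ a perfect $A\otimes A'$-module. Then
\[ (B\otimes\id)\ch(E)=0=(\id\otimes B)\ch(E) \]
in $\HH_*(A)\otimes\HH_*(A')$. In particular, $(\id\otimes B)\ch(A)=0$.
\end{theorem}

\begin{remark}
We do not prove (S) in full for these algebras. Nor do we know whether Theorem~\ref{thm:main} holds when only $A$ itself, rather than a model, has homology bounded above.
\end{remark}

The proofs of Deligne--Illusie, Kaledin and Mathew end with a dimension count, which is impossible when Hochschild homology is infinite-dimensional. We use torsion instead. Informally, for a smooth algebra with homology bounded above which lifts to the sphere spectrum, the Frobenius identifies the $p$-completions of the Hochschild complex with the differentials $b+pB$ and $b+B$. For the second differential and large $p$, the Chern character of a bimodule is a finite sum of external products, because this is so over $\Q$. Hence the same is true for the first differential. But there the image of Connes' map consists of $p$-power torsion classes, and these pair to zero with each factor of an external product.

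Two ingredients are due to others. The use of lifts to the sphere spectrum comes from Mathew \cite{Mat}. The comparison of the two differentials is a variant of Mao's theorem \cite[\S\S4--5]{Mao} that the de-completed Tate construction agrees with the usual one on the Hochschild homology of smooth bounded algebras. We prove it by his reduction to the free bimodule.

\begin{notation}\label{not:main}
Tensor products and endomorphism algebras are derived, and modules are right modules unless otherwise stated. We identify DG-algebras over a commutative ring $R$ with $\mathbb{E}_1$-$R$-algebras. An object is \emph{bounded above} if $\pi_n$ vanishes for $n\gg0$. We denote by $\T$ the circle group, and write $\pi_*\Z^{h\T}=\Z[u]$ with $|u|=-2$. An object $L\in D(R)^{B\T}$ is represented by a mixed complex $(L,b,B)$, and then $L^{h\T}$ and $L_{h\T}$ are represented by $L[[u]]$ and $L((u))/uL[[u]]$, with differential $b+uB$.

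An algebra over an $\mathbb{E}_\infty$-ring is \emph{of finite type} if it is a compact $\mathbb{E}_1$-algebra, that is, a retract of a finite cell algebra. We use the following standard facts, see \cite[\S2]{TV}, \cite{Toe} and \cite[\S4.6.4]{HA}. Algebras of finite type are smooth. If $C$ is smooth, then a $C$-$D$-bimodule which is perfect over $D$ is a perfect bimodule. Finally, algebras of finite type, perfect modules, and maps and equivalences between them descend along filtered colimits of base rings.
\end{notation}

\section{The Frobenius of a smooth ring spectrum}\label{sec:frobenius}

Fix a prime $p$. In this section, we linearize the cyclotomic Frobenius over $\Z$, and show that the result is an equivalence for smooth ring spectra whose integral homology is bounded above. We use cyclotomic spectra in the sense of \cite{NS}, and identify $\T/C_p$ with $\T$ by the $p$-th power map.

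\begin{remark}\label{rem:THH}
We recall what we need about topological Hochschild homology.
\begin{enumerate}
\item $\THH$ is a symmetric monoidal functor from small idempotent-complete stable $\infty$-categories to cyclotomic spectra, see \cite[\S IV.2]{NS} and \cite{AMN}. For an $\mathbb{E}_1$-ring $\bA$, we have $\THH(\Perf(\bA))\simeq\THH(\bA)$, and a $\T$-equivariant equivalence $\THH(\bA)\otimes\Z\simeq\HH(\bA\otimes\Z/\Z)$.
\item For an $\bA$-bimodule $\bM$, the spectrum $\THH(\bA;\bM^{\otimes_{\bA}p})$ has a $C_p$-action, and there is a map
\[ \THH(\bA;\bM)\longrightarrow\THH(\bA;\bM^{\otimes_{\bA}p})^{tC_p}, \]
both natural in the pair $(\bA,\bM)$ \cite[\S6]{KMN}. This map is the cyclotomic Frobenius when $\bM=\bA$, and the Tate diagonal when $\bA=\Sph$.
\end{enumerate}
\end{remark}

\begin{construction}\label{cons:linearize}
Let $Y$ be a spectrum with $C_p$-action. The \emph{linearization} of a map $X\to Y^{tC_p}$ is the composite
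\[ X\otimes\Z^{tC_p}\longrightarrow Y^{tC_p}\otimes\Z^{tC_p}\longrightarrow(Y\otimes\Z)^{tC_p}. \]
For a cyclotomic spectrum $X$, the linearization of the Frobenius is a $\T$-equivariant map
\[ \varphi_X\colon X\otimes\Z^{tC_p}\longrightarrow(X\otimes\Z)^{tC_p}. \]
It is a lax symmetric monoidal natural transformation in $X$, and $\varphi_{\Sph}$ is the identity.
\end{construction}

\begin{lemma}\label{lem:exact}
Let $\bA$ be an $\mathbb{E}_1$-ring. Then the functor
\[ \bM\longmapsto\bigl(\THH(\bA;\bM^{\otimes_{\bA}p})\otimes\Z\bigr)^{tC_p} \]
on $\bA$-bimodules is exact.
\end{lemma}

\begin{proof}
We argue as in \cite[Prop.~III.1.1]{NS}. View a fiber sequence $\bM'\to\bM\to\bM''$ as a two-step filtration of $\bM$. It induces a finite $C_p$-equivariant filtration of $\THH(\bA;\bM^{\otimes_{\bA}p})\otimes\Z$. The first and last graded pieces are the corresponding objects for $\bM'$ and $\bM''$. The others are sums indexed by nonempty proper subsets of $C_p$. Since $C_p$ permutes these subsets freely, their Tate constructions vanish.
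\end{proof}

\begin{lemma}\label{lem:diagonal}
Let $X$ be a spectrum such that $X\otimes\Z$ is bounded above. Then the linearized Tate diagonal
\[ X\otimes\Z^{tC_p}\longrightarrow(X^{\otimes p}\otimes\Z)^{tC_p} \]
is an equivalence.
\end{lemma}

\begin{proof}
Both sides are exact in $X$, and the map is the identity for $X=\Sph$. Thus it is an equivalence for finite spectra. Write $X$ as a filtered colimit of finite spectra $X_\alpha$. Put $W=X\otimes\Z$, $W_\alpha=X_\alpha\otimes\Z$, and $T(-)=((-)^{\otimes_{\Z}p})^{tC_p}$. Since the source preserves colimits, it suffices to show that $\colim_\alpha T(W_\alpha)\to T(W)$ is an equivalence.

Choose $m$ such that $W\simeq\tau_{\le m}W$. Then this map factors as
\[ \colim_\alpha T(W_\alpha)\longrightarrow\colim_\alpha T(\tau_{\le m}W_\alpha)\longrightarrow T(W). \]
The maps $W_\alpha\to\tau_{\le m}W_\alpha$ form a map of filtered diagrams of perfect $\Z$-modules, which is an equivalence on colimits. It is therefore an equivalence in $\operatorname{Ind}(\Perf(\Z))\simeq D(\Z)$, so the first arrow is an equivalence. The objects $(\tau_{\le m}W_\alpha)^{\otimes_{\Z}p}$ are concentrated in degrees $\le p(m+1)$. Homotopy orbits preserve all colimits. Homotopy fixed points preserve filtered colimits of uniformly bounded above objects, because $BC_p$ has finite skeleta. Hence the second arrow is an equivalence as well.
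\end{proof}

We call an $\mathbb{E}_1$-ring \emph{smooth} if it is perfect as a bimodule over itself.

\begin{proposition}[cf.~{\cite[\S\S4--5]{Mao}}]\label{prop:segal}
Let $\bA$ be a smooth $\mathbb{E}_1$-ring such that $\bA\otimes\Z$ is bounded above. Then $\THH(\bA)\otimes\Z$ is bounded above, and $\varphi_{\THH(\bA)}$ is an equivalence.
\end{proposition}

\begin{proof}
Consider the bimodules $\bM$ such that $\THH(\bA;\bM)\otimes\Z$ is bounded above, and such that the linearization
\[ \THH(\bA;\bM)\otimes\Z^{tC_p}\longrightarrow\bigl(\THH(\bA;\bM^{\otimes_{\bA}p})\otimes\Z\bigr)^{tC_p} \]
of the map in Remark~\ref{rem:THH}(2) is an equivalence. By Lemma~\ref{lem:exact}, they form a thick subcategory. Since $\bA$ is smooth, it suffices to show that this subcategory contains the free bimodule $\bA\otimes\bA$.

The map of pairs $(\Sph,\bA)\to(\bA,\bA\otimes\bA)$, given on coefficients by $a\mapsto a\otimes1$, induces an equivalence
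\[ \bA^{\otimes n}\longrightarrow\THH\bigl(\bA;(\bA\otimes\bA)^{\otimes_{\bA}n}\bigr) \]
for every $n\ge1$. The case $n=1$ gives the boundedness. By naturality, the cases $n=1$ and $n=p$ identify the map in question with the linearized Tate diagonal of the spectrum $\bA$. We conclude by Lemma~\ref{lem:diagonal}.
\end{proof}

\section{Decomposability of Chern characters}\label{sec:decomposable}

We now take homotopy $\T$-fixed points of the source and the target of $\varphi_X$. This gives the two $p$-adic forms of cyclic homology described in the introduction. We then transport a K\"unneth decomposition from one to the other.

\begin{construction}\label{cons:FG}
For $M\in D(\Z)^{B\T}$, put
\[ F_p(M)=(M\otimes_{\Z}\Z^{tC_p})^{h\T},\qquad G_p(M)=(M^{tC_p})^{h(\T/C_p)}. \]
In the first formula, $\T\cong\T/C_p$ acts on $\Z^{tC_p}$ by the residual action, and the tensor product is formed along the equivariant $\mathbb{E}_\infty$-map $\Z\to\Z^{hC_p}\to\Z^{tC_p}$. Both functors are lax symmetric monoidal, and have the same value $\Lambda_p$ on $\Z$. There are lax symmetric monoidal transformations
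\[ \iota\colon M^{h\T}\longrightarrow F_p(M),\qquad \can\colon M^{h\T}\simeq(M^{hC_p})^{h(\T/C_p)}\longrightarrow G_p(M). \]
For a cyclotomic spectrum $X$, Construction~\ref{cons:linearize} gives a $\Lambda_p$-linear lax symmetric monoidal transformation
\[ \varphi\colon F_p(X\otimes\Z)\longrightarrow G_p(X\otimes\Z). \]
\end{construction}

\begin{lemma}\label{lem:coefficients}
We have $\pi_*\Lambda_p=\Z_p[u^{\pm1}]$, where $u$ denotes $\can(u)$. Moreover, $\iota(u)=pu$.
\end{lemma}

\begin{proof}
By \cite[Lem.~II.4.2]{NS}, $\Lambda_p$ is the $p$-completion of $\Z^{t\T}$. For $M=\Z$, the map $\iota$ is the inflation $\Z^{h(\T/C_p)}\to\Z^{h\T}$ followed by $\can$. The map $\T\to\T/C_p$ has degree $p$, so the inflation multiplies the generator of $H^2$ by $p$.
\end{proof}

We write $\times$ for the external products of any of the functors $(-)^{h\T}$, $F_p$ and $G_p$. A class is \emph{decomposable} if it is a finite sum of external products of homogeneous classes.

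\begin{lemma}\label{lem:kunneth}
Let $M,M'\in D(\Z)^{B\T}$ be bounded above, and $z\in\pi_0(M\otimes_{\Z}M')^{h\T}$. Then there are integers $d\ge1$ and $m\ge0$ such that $du^mz$ is decomposable.
\end{lemma}

\begin{proof}
Consider the map
\[ M^{h\T}\otimes_{\Z^{h\T}}M'^{\,h\T}\longrightarrow(M\otimes_{\Z}M')^{h\T}. \]
It is an equivalence modulo $u$, since $L^{h\T}/u\simeq L$ for every $L\in D(\Z)^{B\T}$. Its target is bounded above. So is its source, by the Tor spectral sequence, as $\Z[u]$ has global dimension $2$. Thus its cofiber is both $u$-periodic and bounded above, hence zero. After inverting $u$ and all nonzero integers, the coefficient ring becomes the graded field $\Q[u^{\pm1}]$, over which every class in a tensor product is decomposable. It remains to clear denominators.
\end{proof}

\begin{proposition}\label{prop:decomposable}
Let $\bA$ and $\bA'$ be smooth $\mathbb{E}_1$-rings such that $\bA\otimes\Z$ and $\bA'\otimes\Z$ are bounded above. Put $M=\THH(\bA)\otimes\Z$ and $M'=\THH(\bA')\otimes\Z$. Let
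\[ c\colon\Z\longrightarrow M\otimes_{\Z}M' \]
be the $\T$-equivariant map induced by a perfect $\bA\otimes\bA'$-module. Then, for all but finitely many primes $p$, the class $F_p(c)(1)\in\pi_0F_p(M\otimes_{\Z}M')$ is decomposable.
\end{proposition}

\begin{proof}
Let $z=c^{h\T}(1)$, choose $d$ and $m$ as in Lemma~\ref{lem:kunneth}, and let $p\nmid d$. Then $du^m$ is a unit of $\pi_*\Lambda_p$, so $G_p(c)(1)=\can(z)$ is decomposable.

A perfect module defines an exact functor $\Perf(\Sph)\to\Perf(\bA\otimes\bA')$. Thus $c$ is obtained from a map of cyclotomic spectra $\Sph\to\THH(\bA)\otimes\THH(\bA')$ by tensoring with $\Z$. By naturality of $\varphi$, we get
\[ \varphi\bigl(F_p(c)(1)\bigr)=G_p(c)(1). \]
Proposition~\ref{prop:segal} applies to $\bA$, $\bA'$ and $\bA\otimes\bA'$. Hence $\varphi$ is an equivalence for each of $M$, $M'$ and $M\otimes_{\Z}M'$. Since it respects external products, the result follows.
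\end{proof}

\begin{remark}
We also have $F_p(c)(1)=\iota(z)$. However, applying $\iota$ directly to Lemma~\ref{lem:kunneth} only shows that $p^m\iota(z)$ is decomposable. The Frobenius removes the factor $p^m$, and the next section depends on this.
\end{remark}

\section{Degeneration modulo large primes}\label{sec:modp}

In this section, $K$ is a number field, and $\cO=\cO_K[1/N]$, where $N$ is divisible by the discriminant of $K$. Thus $\cO$ is finite \'etale over $\Z[1/N]$. We prove the integral statement from which our results in characteristic $0$ follow.

\begin{construction}\label{cons:contraction}
Let $R$ be a commutative ring, $A$ and $A'$ DG-algebras over $R$, and $E$ a perfect $A\otimes_RA'$-module. It induces a $\T$-equivariant map
\[ c_E\colon R\longrightarrow\HH(A/R)\otimes_R\HH(A'/R), \]
whose underlying class is $\ch(E)$. Let $L\in D(R)^{B\T}$, and let $\lambda\colon L\otimes_R\HH(A/R)\to R$ be a $\T$-equivariant $R$-linear map. The \emph{contraction} of $\lambda$ with $E$ is the map
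\[ g=(\lambda\otimes\id)\circ(\id\otimes c_E)\colon L\longrightarrow\HH(A'/R). \]
It is compatible with base change in $R$.
\end{construction}

\begin{theorem}\label{thm:modp}
Let $A$ and $A'$ be DG-algebras of finite type over $\cO$ which are bounded above, and $E$ a perfect $A\otimes_{\cO}A'$-module. Then the following holds for all but finitely many primes $p$. For every $L$ and $\lambda$ as in Construction~\ref{cons:contraction}, and every $\eta\in\pi_n(L_{h\T})$, we have
\[ g(B\eta)\in p\cdot\HH_{n+1}(A'/\cO). \]
\end{theorem}

We first lift the data to the sphere spectrum, following \cite{Mat}.

\begin{lemma}\label{lem:lift}
Let $A$, $A'$ and $E$ be as in Theorem~\ref{thm:modp}. After replacing $N$ by a multiple, there are smooth $\mathbb{E}_1$-rings $\bA$, $\bA'$ with $\bA\otimes\Z\simeq A$ and $\bA'\otimes\Z\simeq A'$, and a perfect $\bA\otimes\bA'$-module $\mathbf{E}$ such that $\mathbf{E}\otimes\Z$ is the restriction of $E$ to $A\otimes_{\Z}A'$.
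\end{lemma}

\begin{proof}
Let $\Sph_{\cO}$ be the \'etale $\mathbb{E}_\infty$-$\Sph[1/N]$-algebra with $\pi_0\Sph_{\cO}=\cO$ \cite[Thm.~7.5.0.6]{HA}. We have $\Sph_{\cO}\otimes\Z\simeq\cO$. Since the higher stable stems are torsion, we also have
\[ \colim_{r}\Sph_{\cO}[1/r!]\simeq\Sph_{\cO}\otimes\Q\simeq K. \]
Therefore, after enlarging $N$, the algebras $A\otimes_{\cO}K$ and $A'\otimes_{\cO}K$ descend to $\Sph_{\cO}$-algebras $\bA$ and $\bA'$ of finite type, and $E\otimes_{\cO}K$ descends to a perfect $\bA\otimes_{\Sph_{\cO}}\bA'$-module $\mathbf{E}$. Their base changes to $\cO$ agree with $A$, $A'$ and $E$ over $K$, hence over $\cO$ after enlarging $N$ again.

By \'etaleness, the multiplication exhibits $\Sph_{\cO}$ as a direct factor of $\Sph_{\cO}\otimes\Sph_{\cO}$. Thus $\bA\otimes_{\Sph_{\cO}}\bA'$ is a direct factor of $\bA\otimes\bA'$, and $\mathbf{E}$ is perfect over the latter. For the same reason, the smooth $\Sph_{\cO}$-algebras $\bA$ and $\bA'$ are smooth $\mathbb{E}_1$-rings.
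\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modp}]
Inverting finitely many primes does not affect divisibility by the others. We may therefore choose lifts as in Lemma~\ref{lem:lift}, and use the notation of Proposition~\ref{prop:decomposable}. Since $\HH(\cO/\Z)\simeq\cO$, we have $M\simeq\HH(A/\cO)$ and $M'\simeq\HH(A'/\cO)$. The base change of $\mathbf{E}\otimes\Z$ to the direct factor $A\otimes_{\cO}A'$ is $E$. It follows that, as a map in $D(\Z)^{B\T}$, the contraction $g$ is the composite
\[ L\xrightarrow{\id\otimes c}L\otimes_{\Z}M\otimes_{\Z}M'\xrightarrow{\lambda\otimes\id}\cO\otimes_{\Z}M'\longrightarrow M', \]
where the last map is the action of $\cO$. By Proposition~\ref{prop:decomposable}, for all but finitely many $p$ we have $p\nmid N$ and
\[ F_p(c)(1)=\sum_ie_i\times e'_i,\qquad e_i\in\pi_*F_p(M),\quad e_i'\in\pi_*F_p(M'). \]
Fix such a prime. By the lax monoidal structure on $F_p$, we get
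\begin{equation}\label{eq:contraction}
F_p(g)(x)=\sum_i F_p(\lambda)(x\times e_i)\cdot e'_i\qquad\text{for all }x\in\pi_*F_p(L).
\end{equation}
The coefficients $F_p(\lambda)(x\times e_i)$ lie in $\pi_*F_p(\cO)$. As $\cO$ is finite free over $\Z[1/N]$, Lemma~\ref{lem:coefficients} identifies this group with $(\cO\otimes\Z_p)[u^{\pm1}]$, which is torsion-free. So \eqref{eq:contraction} shows that $F_p(g)$ kills every torsion class.

Now represent $\eta$ by a chain $\sum_{i=0}^ju^{-i}\eta_i$ in a mixed complex for $L$. The cycle condition says that
\[ (b+uB)\Bigl(\sum_{i=0}^ju^{-i}\eta_i\Bigr)=uB\eta_0 \]
in $L((u))$. Thus $B\eta_0$ defines a class $\xi\in\pi_{n+1}L^{h\T}$ with $u^{j+1}\xi=0$, whose image in $\pi_{n+1}L$ is $B\eta$. Since $\iota(u)=pu$ and $u$ is a unit of $\pi_*\Lambda_p$, we get $p^{j+1}\iota(\xi)=0$. Hence $F_p(g)(\iota\xi)=0$.

Passing from homotopy fixed points to the underlying object, we find that $g(B\eta)$ maps to zero in $\pi_{n+1}(M'\otimes_{\Z}\Z^{tC_p})$. As a $\Z$-module, $\Z^{tC_p}$ is $\bigoplus_{i\in\Z}\Fp[2i]$, and its unit is the reduction $\Z\to\Fp$ onto the summand $i=0$. So $g(B\eta)$ maps to zero in $\pi_{n+1}(M'\otimes_{\Z}\Fp)$, which means that it is divisible by $p$.
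\end{proof}

\section{Degeneration in characteristic zero}\label{sec:zero}

Hochschild homology of a non-proper algebra may contain nonzero divisible classes. To return to characteristic $0$, we evaluate Theorem~\ref{thm:modp} against functionals which are defined integrally.

\begin{remark}\label{rem:enlarge}
Let $A_R$ be a bounded model. After inverting a nonzero element, $R$ is smooth over $\Z$, hence of finite global dimension. Then every base change of $A_R$ is bounded above. We always assume this, and we will enlarge $R\subseteq k$ without further comment.
\end{remark}

\begin{proposition}\label{prop:numerical}
Let $A_R$ and $A'_R$ be bounded models over $R\subseteq k$, and let $E$, $L$, $\lambda$ and $g$ be as in Construction~\ref{cons:contraction}. Then, for every $\eta\in\pi_n(L_{h\T})$ and every map $\mu\colon\HH(A'_R/R)\to R[n+1]$ in $D(R)$, we have $\mu(g(B\eta))=0$.
\end{proposition}

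\begin{proof}
Suppose that $r=\mu(g(B\eta))\in R$ is nonzero. By the Nullstellensatz, there is a map from $R[1/r]\otimes\Q$ to a number field $K$. As $R$ is finitely generated, this gives a map $R[1/r]\to\cO=\cO_K[1/N]$ for some $N$ divisible by the discriminant. We apply Theorem~\ref{thm:modp} to the base change of all data to $\cO$. It shows that the image of $r$ lies in $p\cO$ for all but finitely many $p$. But this image is a unit of $\cO$, which is a contradiction.
\end{proof}

Finite-dimensional modules provide both $\lambda$ and $\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $y\in\HH_*(P)$ and $\eta\in\HC_*(P^{\op})$ be homogeneous, and choose a bounded model $A_R$. The module structure on $V$ is a map $A_R^{\op}\to\End_k(V)$. Since $A_R$ is of finite type, after enlarging $R$, the module $V$ descends to an $A_R$-module $V_R$ which is perfect over $R$. By smoothness, $V_R$ is perfect over $A_R$. Therefore the formation of $P_R=\End_{A_R}(V_R)$ commutes with base change, and $P_R$ is proper over $R$. Hochschild and cyclic homology commute with filtered colimits, so we may assume that $y$ and $\eta$ are defined over $R$.

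Put $\mathcal{C}=\Perf(A_R)$ and $\mathcal{P}=\Perf(P_R)$, and let $i\colon\mathcal{P}\to\mathcal{C}$ be the fully faithful functor which sends $P_R$ to $V_R$. We have $R$-linear functors
\[ \operatorname{ev}\colon\mathcal{P}\otimes_R\mathcal{C}^{\op}\longrightarrow\Perf(R),\qquad \operatorname{coev}\colon\Perf(R)\longrightarrow\mathcal{C}^{\op}\otimes_R\mathcal{C}. \]
The first is $(X,Y)\mapsto\Hom(Y,iX)$, and the second is given by the diagonal bimodule. The composite $(\operatorname{ev}\otimes\id)\circ(\id\otimes\operatorname{coev})$ is given by the bimodule $V_R\otimes_{A_R}A_R\simeq V_R$, so it is $i$. Thus
\[ i_*\colon\HH(\mathcal{P}/R)\longrightarrow\HH(\mathcal{C}/R) \]
is the contraction of $\lambda=\operatorname{ev}_*$ with the diagonal bimodule. By Proposition~\ref{prop:numerical}, every map from $\HH(\mathcal{C}/R)$ to a shift of $R$ vanishes on $i_*B(\HC_*(\mathcal{P}/R))$.

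The Hochschild homology of a category is naturally equivalent to that of its opposite, equivariantly with respect to the inversion of $\T$. This equivalence preserves the image of Connes' map. Hence every map from $\HH(\mathcal{C}^{\op}/R)$ to a shift of $R$ vanishes on $i^{\op}_*B\eta$. Finally, since $i$ is fully faithful, the Mukai pairing of $\mathcal{P}$ is induced by $\operatorname{ev}\circ(\id\otimes i^{\op})$. We conclude that
\[ \langle y,B\eta\rangle=\operatorname{ev}_*(y\otimes i^{\op}_*B\eta)=0. \qedhere \]
\end{proof}

When Hochschild homology is free, we have enough functionals to treat the first differential.

\begin{proposition}\label{prop:first}
Let $A$ and $A'$ be DG-algebras over $k$ with bounded models $A_R$ and $A'_R$, such that the groups $\HH_n(A_R/R)$ and $\HH_n(A'_R/R)$ are free $R$-modules for all $n$. Then, for every perfect $A\otimes A'$-module $E$, we have
\[ (B\otimes\id)\ch(E)=0=(\id\otimes B)\ch(E). \]
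\end{proposition}

\begin{proof}
By symmetry, it suffices to prove the first equality. By freeness, both Hochschild complexes are equivalent in $D(R)$ to their homology. So the hypothesis survives enlarging $R$, and we may assume that $E$ is defined over $R$. It is then enough to show that $(\nu B\otimes\mu)\ch(E)=0$ for all maps $\nu\colon\HH(A_R/R)\to R[-n]$ and $\mu\colon\HH(A'_R/R)\to R[n+1]$ in $D(R)$.

Let $L=R\eta_0\oplus R\,B\eta_0$ be the free mixed complex on a generator $\eta_0$ of degree $n$, and let $\eta\in\pi_n(L_{h\T})$ be the class of $\eta_0$. By adjunction, $\nu$ extends to an equivariant map $\lambda\colon L\otimes_R\HH(A_R/R)\to R$ with $\lambda(\eta_0\otimes a)=\nu(a)$. Equivariance gives $\lambda(B\eta_0\otimes a)=\pm\nu(Ba)$ on homology, with a sign depending only on $n$. Thus $g(B\eta)=\pm(\nu B\otimes\id)\ch(E)$, and Proposition~\ref{prop:numerical} applies.
\end{proof}

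\begin{question}
Does Theorem~\ref{thm:main} hold for every DG-algebra of finite type over $k$ which is bounded above?
\end{question}

\section{Bounded models}\label{sec:models}

In this section, we construct bounded models, and deduce the remaining statements of the introduction. The main point is that, for modules over an algebra of finite type, perfectness over the other side can be spread out.

\begin{lemma}\label{lem:spread}
Let $C$ be an algebra of finite type over a commutative ring $R$, let $D=\colim_jD_j$ be a filtered colimit of $R$-algebras, and let $W$ be a perfect $C$-$D_i$-bimodule. If $W\otimes_{D_i}D$ is perfect over $D$, then $W\otimes_{D_i}D_j$ is perfect over $D_j$ for some $j\ge i$.
\end{lemma}

\begin{proof}
The perfect $D$-module $W\otimes_{D_i}D$ descends to a perfect $D_j$-module $W'$. Its endomorphism algebra is the filtered colimit of those of the base changes of $W'$. Since $C$ is compact, the action of $C$ descends to $W'$ after increasing $j$. Since $C$ is smooth, $W'$ is then a perfect bimodule. The perfect bimodules $W'$ and $W\otimes_{D_i}D_j$ become equivalent over $D$, hence after increasing $j$ once more.
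\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
(1) Let $R$ be generated by the coefficients of the differential. The same formulas define a finite cell DG-algebra over $R$, whose underlying complex vanishes in positive degrees.

(2) Choose a Lie algebra $\mathfrak{g}_R$, finite free over $R$, which is a model of the given one. The cobar construction of its Chevalley--Eilenberg coalgebra is a finite cell resolution of the discrete algebra $U(\mathfrak{g}_R)$. Polynomial algebras are the abelian case. If $X$ is a finite classifying space of $G$, then $\Z[G]\simeq\Z[\Omega X]$. This is of finite type, because the functor $\Z[\Omega(-)]$ from pointed connected spaces to algebras preserves colimits, and sends the circle to the algebra $\Z[t^{\pm1}]$, which is of finite type.

(3) We first show that $A$ is of finite type, extending the argument of \cite[\S2]{TV} for smooth and proper algebras. For a $k$-algebra $D$, let $\mathcal{M}(D)$ be the $\infty$-category of $A$-$D$-bimodules which are perfect over $D$. The space of algebra maps $A\to D$ is the fiber of $\mathcal{M}(D)^{\simeq}\to\Perf(D)^{\simeq}$ over $D$. So it suffices to show that $\mathcal{M}$ preserves filtered colimits.

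Let $D=\colim_jD_j$. Since $A$ is smooth, $\mathcal{M}(D)$ consists of perfect bimodules. Thus $\colim_j\mathcal{M}(D_j)\to\mathcal{M}(D)$ is fully faithful, and every object of the target descends to a perfect $A$-$D_i$-bimodule $W$. As $A$ is perfect over $Z$, the restriction of $W$ is a perfect $Z$-$D_i$-bimodule. By Lemma~\ref{lem:spread} with $C=Z$, the bimodule $W\otimes_{D_i}D_j$ lies in $\mathcal{M}(D_j)$ for some $j$. This proves essential surjectivity.

We can now choose a bounded model $Z_R$, a model $A_R$ of finite type, and a model $Z_R\to A_R$ of the given map. The $Z_R$-$A_R$-bimodule $A_R$ is perfect, since it is perfect over $A_R$ and $Z_R$ is smooth. Its base change to $k$ is perfect over $Z$. We apply Lemma~\ref{lem:spread} to $C=A_R^{\op}$ and to the algebras $(Z_R\otimes_RR')^{\op}$, where $R'$ runs through the finitely generated $R$-subalgebras of $k$. After enlarging $R$, we find that $A_R$ is perfect over $Z_R$. It is therefore bounded above.
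\end{proof}

\begin{lemma}\label{lem:free}
Let $A$ be a smooth DG-algebra over $k$ which is proper over an affine base. Then $A$ has a bounded model $A_R$ such that $\HH_n(A_R/R)$ is a free $R$-module for all $n$.
\end{lemma}

\begin{proof}
We may assume that the base is a polynomial algebra $k[z]=k[z_1,\dots,z_m]$. Then $A$ is perfect over $k[z]$. By the proof of Proposition~\ref{prop:examples}(3), there is a bounded model $A_R$ with a map of algebras $R[z]\to A_R$, such that $A_R$ is a perfect left $R[z]$-module.

This map need not be central. However, each $z_i$ defines an endomorphism of the diagonal bimodule of $A$. As the diagonal bimodule is perfect, after enlarging $R$ these endomorphisms descend to elements $\zeta_i$ of the commutative ring $\HH^0(A_R/R)$. We may also assume that $\zeta_i$ and $z_i$ have the same image in $\pi_0A_R$. Letting $\zeta_i$ act on the first factor makes
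\[ W\longmapsto\pi_*\bigl(A_R\otimes_{A_R^{\op}\otimes_RA_R}W\bigr) \]
a homological functor from bimodules to graded modules over the Noetherian ring $R[z]$. Its value on the free bimodule is $\pi_*A_R$, which is finitely generated. Hence its value on every perfect bimodule is finitely generated. In particular, $\HH_*(A_R/R)$ is a finitely generated $R[z]$-module. By Grothendieck's generic freeness, its finitely many nonzero graded pieces become free over $R$ after inverting a nonzero element of $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
Let $Z$ be the affine base, and let $V\in\Perf(A)$ be the image of $P$, so that $P\simeq\End_A(V)$. Then $\pi_*V$ is a finitely generated $Z$-module. Since $Z$ is central, it acts on $\pi_*V$ through the finite-dimensional algebra $\pi_0P$. So $\pi_*V$ is finite-dimensional. By Lemma~\ref{lem:free}, $A$ is arithmetically bounded, and Theorem~\ref{thm:main} applies.
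\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Choose models of $A$ and $A'$ as in Lemma~\ref{lem:free}, pass to a common ring $R$, and apply Proposition~\ref{prop:first}. For the last assertion, apply this to the pair $(A^{\op},A)$ and the diagonal bimodule.
\end{proof}

\begin{question}
Does (S) hold for every smooth DG-algebra which is proper over an affine base?
\end{question}

\end{document}
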